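\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Om{\Omega}
\def\Omt{\tilde{\Omega}}
\def\e{\varepsilon}
\def\ph{\varphi}
\def\dd{\mathsf{d}}
\def\LL{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Local Data Magnetic Neumann-Dirichlet]{Local Data for the Neumann-Dirichlet Magnetic Schr\"odinger Problem with Unbounded Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Neumann-to-Dirichlet map of a magnetic Schr\"odinger operator, with inputs and outputs on one arbitrary open subset of the boundary, determines the magnetic and electric potentials up to gauge. The potentials may be complex or matrix valued, and need only lie in $L^{2n}$ and $L^{2n/3}$. The domain is any Lipschitz domain in a known Riemannian manifold of dimension $n\geq 2$. The same holds for the Dirichlet-to-Neumann map. The main tool is a Carleman estimate for functions of two points, which holds outside a thin tube around the diagonal and needs no boundary condition on the tube.
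\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth Riemannian manifold of dimension $n\geq 2$, for example $\R^n$, and let $\Om\subset M$ be a connected open set with compact closure and nonempty Lipschitz boundary. The metric is regarded as known. Given a vector field $A$ and a function $q$ on $\Om$, both with values in the complex $r\times r$ matrices, consider the operator
\[
\LL_{A,q}=-(\nabla+iA)\cdot(\nabla+iA)+q
\]
on $\C^r$-valued functions. The usual magnetic Schr\"odinger operator is the case $r=1$. When the problem
\[
\LL_{A,q}u=0 \mbox{ in }\Om,\qquad \nu\cdot(\nabla+iA)u=f\mbox{ on }\partial\Om
\]
has a unique solution $u\in H^1(\Om)$ for every $f\in H^{-1/2}(\partial\Om)$, we write $N_{A,q}f=u|_{\partial\Om}$. We ask how small a part of $N_{A,q}$ still determines $A$ and $q$.

For full data on a Euclidean domain with $n\geq3$, uniqueness goes back to Sylvester and Uhlmann \cite{SU} and Nakamura, Sun and Uhlmann \cite{NSU}. Krupchyk and Uhlmann \cite{KU} proved it for bounded $A$ and $q$, and Haberman \cite{Ha} allowed certain small unbounded $A$ in dimension three. The partial data theorems in \cite{KSU,DKSU,Ch1,Se} concern the Dirichlet-to-Neumann map, with measurements on front or back faces of $\Om$.

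Our starting point is Chung's theorem \cite{Ch} for the Neumann-to-Dirichlet map. There $\Om$ is a smooth simply connected Euclidean domain of dimension at least three, $r=1$, $A_j\in C^2$, $q_j\in L^\infty$, and $\nu\cdot A_1=\nu\cdot A_2$. The inputs are supported near one face and the outputs are measured near the other, so that the two sets cover $\partial\Om$. For $A=0$, Busch and Tzou \cite{BT} treat partial Neumann data with $q\in L^{n/2}$. In the plane, Imanuvilov, Uhlmann and Yamamoto \cite{IUY} allow an arbitrary open set when $A=0$ and $q\in W^{1,p}$, $p>2$.

Arbitrary open sets in higher dimensions have recently been reached for Dirichlet data. Two preprints of OpenAI determine a smooth metric \cite{O1}, and a smooth metric together with a smooth unitary connection of rank two \cite{O2}. The first also covers smooth scalar conductivities, and neither has a potential $q$. C\^arstea, Liimatainen, Lin and Trad \cite{CLLT} recover a real-analytic metric and potential. In dimension three, Uhlmann and Wang \cite{UW} recover a potential near the measured set.

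Our main result is the following.

\begin{theorem}\label{Main}
Let $\Gamma\subset\partial\Om$ be any nonempty open set. Let $A_1,A_2\in L^{2n}(\Om)$ and $q_1,q_2\in L^{2n/3}(\Om)$ be such that $N_{A_1,q_1}$ and $N_{A_2,q_2}$ are defined. Then
\[
N_{A_1,q_1}f|_\Gamma=N_{A_2,q_2}f|_\Gamma\quad\mbox{for all $f\in H^{-1/2}(\partial\Om)$ supported in }\Gamma
\]
if and only if there is a matrix function $m$ with $m,m^{-1}\in W^{1,2n}(\Om)$ and
\begin{equation}\label{gauge}
m|_\Gamma=I,\qquad A_2=m^{-1}A_1m-im^{-1}\nabla m,\qquad q_2=m^{-1}q_1m.
\end{equation}
In particular, if $r=1$ then $dA_1=dA_2$ and $q_1=q_2$.
\end{theorem}

The input and output sets in \cite{Ch} always overlap, so Theorem \ref{Main} contains the main theorem of that paper. To our knowledge the class $A\in L^{2n}$ is new for $n\geq3$ even with full data.

We prove a more general statement, with no solvability assumption. Let
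\begin{equation}\label{class}
Lu=-\dv(\nabla u+Yu)+X\cdot\nabla u+qu,\qquad X,Y\in L^{2n},\quad q\in L^{2n/3},
\end{equation}
with matrix coefficients. The bilinear transpose $L^t$ is of the same form. For a solution $u\in H^1(\Om)$ let $\partial_Lu=\nu\cdot(\nabla u+Yu)\in H^{-1/2}(\partial\Om)$, defined by the bilinear form of $L$. The \emph{local Neumann data} of $L$ are the pairs $(u|_\Gamma,\partial_Lu|_\Gamma)$, where $Lu=0$ and $\supp\partial_Lu\subset\Gamma$. The \emph{local Dirichlet data} are the same pairs, for solutions with $\supp(u|_{\partial\Om})\subset\Gamma$.

\begin{theorem}\label{General}
Suppose $L_1,L_2$ are of the form \eqref{class} and have the same local Neumann data, or the same local Dirichlet data, on a nonempty open set $\Gamma$. Then there is $m$ with $m,m^{-1}\in W^{1,2n}(\Om)$, $m|_\Gamma=I$, and $L_1(mu)=mL_2u$ for all $u\in H^1_{\rm loc}(\Om)$.
\end{theorem}

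\begin{cor}\label{Cond}
Let $\gamma_1,\gamma_2\in W^{1,2n}(\Om)$ be positive on $\overline\Om$ and equal on $\Gamma$. If the operators $\dv\gamma_j\nabla$ have the same local Neumann data, or the same local Dirichlet data, then $\gamma_1=\gamma_2$.
\end{cor}

This includes Lipschitz conductivities, for which the full data theorem is due to Caro and Rogers \cite{CR}; see \cite{CJLT} for rougher conductivities. For Dirichlet data in $\R^n$, equality on $\Gamma$ follows from boundary determination \cite{Br}.

The inputs and outputs in Theorem \ref{Main} cannot be placed on arbitrary disjoint sets. Take $\Om=(0,1)^n$, $A_j=0$, $q_1=q(x_1)>0$ and $q_2=q(1-x_1)$, with inputs on the face $x_1=0$ and outputs on the face $x_1=1$. Separation of variables and the symmetry of the one-dimensional Green function show that the two sets of measurements coincide. Examples of this kind are studied in \cite{DKN}. On the other hand, we do not reach the scale invariant class $A\in L^n$, $q\in L^{n/2}$, and we do not know whether the theorem holds there. Our exponents are those allowed by the inequality
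\begin{equation}\label{GN}
\|\beta f\|_{L^2}^2\leq C\|\beta\|_{L^{2n}}^2\|f\|_{L^2}\|\nabla f\|_{L^2},\qquad f\in H^1(\R^n),
\end{equation}
which follows from H\"older's inequality and the Sobolev inequality for $|f|^2\in W^{1,1}$.

The main new ingredient is a Carleman estimate. Call a smooth metric $g_0$ on $\R^n$ \emph{nearly Euclidean} if $\sum_j(g_0)_{ij}x_j=x_i$, $\frac12I\leq g_0\leq2I$, its sectional curvatures lie in $[-1,1]$, and $\nabla^2|x|^2\geq g_0$. For $\lambda\geq1$ and $0<\sigma<1$ put
\[
\kappa(x)=e^{-\lambda(|x|^2-\sigma)},
\]
let $\dd(x,y)$ be the distance in the metric $g=\kappa^{-2}g_0$, and set
\[
\ell=\dd-1,\qquad k=n-\tfrac12,\qquad \Theta=\dd^{k}(1-1/\dd)_+^4 .
\]

\begin{theorem}\label{Carl}
Let $g_0$ be nearly Euclidean. There are $\lambda_0$ and $C$, depending only on $g_0$, such that for $\lambda\geq\lambda_0$,
\[
\lambda^{\frac12}\iint_{\dd>1}\frac{\Theta\,(\beta(x)^2+\beta(y)^2)}{\kappa(x)^2\ell^2}\,|w|^2
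\leq C\|\beta\|_{L^{2n}}^2\iint_{\dd>1}\Theta\,\big(|\Delta_xw|^2+|\Delta_yw|^2\big)
\]
for all real $\beta\in L^{2n}(\R^n)$ and all $w\in H^2(\R^{2n})$ with compact support in $\{|x|,|y|<2,\ |x-y|<\lambda^{-3}\}$. The Laplacians and volumes are those of $g_0$.
\end{theorem}

Nothing is required of $w$ on $\{\dd=1\}$. The estimate therefore applies to kernels whose behaviour at the diagonal is unknown. By a \emph{joint solution} we mean a continuous matrix function $K(x,y)$ whose columns solve $L_1$ in $x$ and whose rows solve $L_2^t$ in $y$. The following proposition takes the place of complex geometrical optics solutions.

\begin{prop}\label{Kernel}
Let $L_1,L_2$ be of the form \eqref{class} on an open set $\Omt\subset M$. Let $U\subset\Omt$ be open and connected, and let $p\in\partial U\cap\Omt$. Suppose $K$ is a joint solution on
\[
\{(x,y)\in\Omt\times\Omt:\ x\neq y,\ x\in U\mbox{ or }y\in U\},
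\]
and $|K|\lesssim\dist(x,y)^{\frac32-n}$ on compact subsets of $U\times U$. Then every neighbourhood of $p$ contains a ball $B\subset U$ with $\partial B\cap\partial U\neq\emptyset$, and a connected open set $V\supset\partial B$, with the following properties. The restriction of $K$ to $(V\cap B)^2$ extends to a joint solution on $\{x,y\in V,\ x\neq y\}$. Moreover, for some sequence $t_j\to0$ this extension satisfies
\begin{equation}\label{small}
t_j^{n-2}\iint_{x,y\in V,\ t_j\leq\dist(x,y)\leq2t_j}|K|^2\longrightarrow0 .
\end{equation}
\end{prop}

The outline of our argument is that of \cite{O1,O2}. One attaches an exterior cap, forms a mixed Green kernel, continues it from crosses, and uses it to transfer solutions across shrinking spheres. Those papers build in turn on \cite{LLS} and \cite{Ze}. We use none of their theorems, which need smooth coefficients, and unlike them we do not recover the metric. Theorem \ref{Carl} replaces their angular estimate, and allows us to finish without differentiating the lower order coefficients. Its proof is a form of the Pestov identity in negative curvature; compare \cite{PS}.

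Section 2 deduces Theorems \ref{Main} and \ref{General} from Proposition \ref{Kernel}. Section 3 collects the facts about the operators \eqref{class} that are used throughout. Theorem \ref{Carl} is proved in Section 4. The extension in Proposition \ref{Kernel} is constructed in Section 5, and \eqref{small} is proved in Section 6.

\section{Proof of Theorems \ref{Main} and \ref{General}}

We use three facts from Section 3: local solution frames (Lemma \ref{frames}), unique continuation (Lemma \ref{three}), and the properties of Green kernels (Lemma \ref{green}). We begin with Theorem \ref{General}.

\subsection{Extending the domain}
Fix two distinct points $p_0,p_1\in\Gamma$. Near each, write $\Om$ as the region below a Lipschitz graph, and raise the graph by a small smooth bump which is positive at that point. This gives a connected Lipschitz domain $\Omt\supset\Om$. We make the bumps so small that the closure of $\Omt\cap\partial\Om$ lies in $\Gamma$. On $\Om_e=\Omt\setminus\overline\Om$ extend both operators by $-\Delta+q_e$, with the same bounded $q_e$.

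Let $\mathcal H=H^1(\Omt)$ in the Neumann case and $\mathcal H=H^1_0(\Omt)$ in the Dirichlet case. The lower order terms are compact, so the bilinear forms define Fredholm operators $L_j:\mathcal H\to\mathcal H^*$ of index zero.

Choose $q_e$ to minimize $\dim\ker L_1$. Then $L_1$ is invertible. Otherwise take nonzero $u\in\ker L_1$ and $v\in\ker L_1^t$. By unique continuation each is nonzero on a dense open set, so $\int q'u\cdot v\neq0$ for some bounded matrix $q'$ supported in $\Om_e$. The kernel of $L_1+\e q'$ is isomorphic to that of its Schur complement, a map $\ker L_1\to(\ker L_1^t)^*$ of the form $\e q'+O(\e^2)$. This map is nonzero for small $\e\neq0$, contradicting minimality.

Suppose $u_1\in\mathcal H$ and $L_1u_1=f\in C_0^\infty(\Om_e)$. Then $u_1|_\Om$ contributes a pair to the local data of $L_1$. Replace $u_1|_\Om$ by an $L_2$-solution with the same pair, and call the result $u_2$. The traces agree on $\Gamma$, and on all of $\partial\Om$ in the Dirichlet case, so $u_2\in\mathcal H$. The conormal derivatives agree when tested on $\mathcal H$, so $L_2u_2=f$. The same construction with the indices exchanged and $f=0$ shows that elements of $\ker L_2$ vanish on $\Om_e$, and hence everywhere. Thus $G_j=L_j^{-1}$ exist, and
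\begin{equation}\label{cap}
G_1f=G_2f\mbox{ on }\Om_e,\qquad f\in C_0^\infty(\Om_e).
\end{equation}

\subsection{The mixed kernel}
Fix a ball $U_0\Subset\Om_e$. Call an open subset of $\Omt$ \emph{good} if it carries an invertible $m\in W^{1,2n}_{\rm loc}$ such that, on this subset,
\[
L_1m=mL_2\qquad\mbox{and}\qquad G_1f=mG_2f\quad\mbox{for all }f\in C_0^\infty(U_0).
\]
The first equation is an identity of operators. By Lemma \ref{green} the second determines $m$. So the union of all good sets is good, and by \eqref{cap} it contains $\Om_e$, where $m=I$. Let $U$ be its component containing $U_0$. We will show that $U=\Omt$.

For $x\in U$, the rows of $G_1(x,y)m(y)$ and of $m(x)G_2(x,y)$ solve $L_2^t$ in $y\in U\setminus\{x\}$. They agree on $U_0\setminus\{x\}$, and therefore on the connected set $U\setminus\{x\}$. Hence
\[
K(x,y)=\begin{cases}m(x)G_2(x,y),&x\in U,\\ G_1(x,y)m(y),&y\in U,\end{cases}
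\]
is well defined for $x\neq y$. By Lemma \ref{green} it satisfies the hypotheses of Proposition \ref{Kernel}.

\subsection{Enlarging the good set}
Suppose $p\in\partial U\cap\Omt$. Take $B$, $V$ and the extended kernel from Proposition \ref{Kernel}. We choose them so near $p$ that $V\cap U_0=\emptyset$ and there is an invertible matrix solution $h_2$ of $L_2$ on $V$. Write $h_2^{-1}L_2h_2=-\Delta+b_2\cdot\nabla$, as in Lemma \ref{frames}.

Let $u=h_2v$ solve $L_2u=0$ on an open set $V'\subset V$. For $x\in V'$ choose $\chi\in C_0^\infty(V')$ equal to one near $x$. Then
\begin{equation}\label{comm}
L_2(\chi u)=h_2\big(-2\nabla\chi\cdot\nabla v-v\Delta\chi+(b_2\cdot\nabla\chi)v\big)
\end{equation}
is in $L^2$ and vanishes near $x$. Define
\[
Tu(x)=\int K(x,y)\,L_2(\chi u)(y)\,dV(y).
\]
The equation in $y$ shows that this does not depend on $\chi$. The equation in $x$ shows that $L_1Tu=0$ on $V'$.

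For $x\in V'\cap B$, take $\chi$ supported in $V'\cap B$. Since $G_2L_2(\chi u)=\chi u$, we get $Tu(x)=m(x)u(x)$. Unique continuation in $V$ now gives
\begin{equation}\label{TG}
TG_2f=G_1f\mbox{ on }V,\qquad f\in C_0^\infty(U_0).
\end{equation}

Put $h_1=Th_2$ and $m'=h_1h_2^{-1}$. We claim that $Tu=m'u$ for every local solution $u$. Indeed,
\[
Tu(x)-m'(x)u(x)=T\big(h_2(v-v(x))\big)(x).
\]
Compute the right side with a cutoff at scale $t$, whose gradient is supported where $t\leq\dist(x,y)\leq2t$. There $v-v(x)=O(t)$, because $v\in C^1$. So the corresponding expression \eqref{comm} has $L^2$ norm $O(t^{n/2-1})$, and
\[
|Tu(x)-m'(x)u(x)|^2\lesssim t^{n-2}\int_{t\leq\dist(x,y)\leq2t}|K(x,y)|^2\,dV(y),
\]
locally uniformly in $x\in V'$. Integrating in $x$ and using \eqref{small} proves the claim.

By \eqref{TG}, $G_1f=m'G_2f$ on $V$. So $m'$ is invertible, by Lemma \ref{green} applied to $G_1$. Then $h_1$ is an invertible matrix solution of $L_1$, and $h_1^{-1}L_1h_1=-\Delta+b_1\cdot\nabla$. Since $T(h_2v)=h_1v$, every local solution of $-\Delta v+b_2\cdot\nabla v=0$ satisfies $(b_1-b_2)\cdot\nabla v=0$. The last part of Lemma \ref{frames} gives $b_1=b_2$, which means that $L_1m'=m'L_2$.

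Thus $V$ is good. It is connected and meets $U$, so $V\subset U$. But $V$ contains a point of $\partial U$. This contradiction shows that $U=\Omt$.

\subsection{The boundary}
Comparing first order terms in $L_1m=mL_2$ by means of \eqref{product} below gives
\begin{equation}\label{ode}
2\nabla m=(X_1-Y_1)m-m(X_2-Y_2).
\end{equation}
If $\mu\in W^{1,2n}_{\rm loc}(\Om)$ is any solution of \eqref{ode}, then $\nabla\log(|\mu|+\e)$ is bounded in $L^{2n}(\Om)$, uniformly in $\e>0$. Morrey's inequality gives $\sup_\Om|\mu|\leq C\inf_\Om|\mu|$. Hence $m\in W^{1,2n}(\Om)$, and likewise $m^{-1}\in W^{1,2n}(\Om)$.

Since $m=I$ on $\Om_e$, we have $m(p_0)=m(p_1)=I$. The same inequality shows that a solution of \eqref{ode} on $\Om$ is determined by its value at $p_0$. So $m|_\Om$ does not depend on the choice of $p_1$, and $m|_\Gamma=I$. This proves Theorem \ref{General}.

\begin{proof}[Proof of Theorem \ref{Main}]
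The operator $\LL_{A,q}$ has the form \eqref{class} with $Y=iA=-X$ and potential $q+A\cdot A$. Equality of the measurements gives equality of the local Neumann data. Equation \eqref{ode} says that $(\nabla+iA_1)m=m(\nabla+iA_2)$ as operators, and then $L_1m=mL_2$ reduces to $q_1m=mq_2$. This is \eqref{gauge}.

Conversely, under \eqref{gauge} the map $u\mapsto mu$ takes $L_2$-solutions to $L_1$-solutions. It multiplies both the trace and the conormal derivative by $m$, which is $I$ on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cond}]
Let $a_j=\frac12\nabla\log\gamma_j$. Multiplying solutions by $\gamma_j^{1/2}$ gives operators \eqref{class} with $X_j=Y_j=-a_j$ and $q_j=|a_j|^2$. These have the same local data, since $\gamma_1=\gamma_2$ on $\Gamma$. By \eqref{ode}, $m=1$, so $L_1=L_2$ on $\Omt$. Applying this to the constant function shows that $z=\frac12\log(\gamma_1/\gamma_2)$, extended by zero, solves $\Delta z+(a_1+a_2)\cdot\nabla z=0$ in $\Omt$. Here the $a_j$ are also extended by zero. Since $z=0$ on $\Om_e$, it vanishes identically.
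\end{proof}

\section{Operators}

A \emph{drift operator} is an operator $P=-\Delta+b\cdot\nabla$ with matrix coefficient $b\in L^{2n}_{\rm loc}$. A smooth conformal change of the metric turns a drift equation into another drift equation with the same solutions.

\begin{lemma}\label{frames}
Let $L$ be as in \eqref{class}. Near every point there is an invertible matrix $h\in W^{1,2n}$ with $Lh=0$. For any such $h$, $P=h^{-1}Lh$ is a drift operator. The $H^1_{\rm loc}$ solutions of a drift equation lie in $W^{2,2n}_{\rm loc}\subset C^1$, and on small balls
\begin{equation}\label{interior}
\sup_{B_{\rho/2}}\big(|v|^2+\rho^2|\nabla v|^2\big)\leq C\rho^{-n}\int_{B_\rho}|v|^2,
\end{equation}
with $C$ locally uniform. Near every point there are $nr$ solutions whose gradients are everywhere linearly independent.
\end{lemma}

\begin{proof}
On a small ball $B_\rho$ we have $\|w\|_\infty\lesssim\rho^{1/2}\|\nabla w\|_{2n}$ for $w\in W_0^{1,2n}$, and $L^{2n/3}\subset W^{-1,2n}$. So $L:W^{1,2n}_0\to W^{-1,2n}$ differs from $-\Delta$ by an operator of norm $O(\rho^{1/2})$, and is invertible. Solving $Lw=-LI$ gives $h=I+w$ with $\|w\|_\infty=O(\rho^{1/2})$. For any matrix $h\in W^{1,2n}$ and smooth $v$,
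\begin{equation}\label{product}
L(hv)=(Lh)v-h\Delta v+\big((X-Y)h-2\nabla h\big)\cdot\nabla v .
\end{equation}
When $Lh=0$ this extends to $v\in H^1_{\rm loc}$ by density, and shows that $P$ is a drift operator.

The regularity and \eqref{interior} follow from the Caccioppoli inequality and the $L^p$ estimates for $\Delta$. Each iteration lowers the reciprocal of the exponent of $\nabla v$ by $1/2n$. Finally, if $v_0$ is linear in coordinates, the solution of $Pw=-Pv_0$ in $W^{2,2n}\cap W^{1,2n}_0(B_\rho)$ has $\|\nabla w\|_\infty=O(\rho^{1/2})$. This gives the last assertion.
\end{proof}

Using frames for $L_1$ and $L_2^t$, we may regard a joint solution locally as a $\C^r\otimes\C^r$-valued solution of two drift equations, one in each variable. Applying \eqref{interior} twice shows that it then satisfies \eqref{interior} on balls in $\R^{2n}$, with $2n$ in place of $n$. It is locally in $C^1\cap H^2$. The square integrable joint solutions on a product form the Hilbert tensor product of the two spaces of square integrable solutions.

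Say that a smooth real function $\ph$ \emph{satisfies} (H) at a point if $\nabla\ph\neq0$ there and
\[
\nabla^2\ph(e,e)+\nabla^2\ph(e',e')>0\quad\mbox{for $e=\nabla\ph/|\nabla\ph|$ and all unit }e'\perp e .
\]
If (H) holds on a compact subset of a coordinate patch, H\"ormander's estimate \cite[Theorem 8.3.1]{Ho} states that
\begin{equation}\label{horm}
\sum_{j=0}^2\tau^{\frac32-j}\|e^{\tau\ph}\nabla^jv\|_2\leq C\|e^{\tau\ph}\Delta v\|_2
\end{equation}
for large $\tau$ and $v\in H^2$ supported in that set. By \eqref{GN} applied to $e^{\tau\ph}\nabla v$,
\[
\|\beta e^{\tau\ph}\nabla v\|_2\leq C\|\beta\|_{2n}\|e^{\tau\ph}\Delta v\|_2 .
\]
Writing $|b|$ as the sum of a bounded function and a function small in $L^{2n}$, we see that \eqref{horm} holds with $P$ in place of $\Delta$.

For open sets $E,V\subset D$, say that $(E,V,D)$ \emph{has exponent} $\theta\in(0,1)$ if
\[
\|v\|_{L^2(V)}\leq C\|v\|_{L^2(E)}^\theta\|v\|_{L^2(D)}^{1-\theta}
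\]
for all solutions $v\in L^2(D)$ of $Pv=0$. By H\"older's inequality, this remains true after integrating the squared norms over a parameter.

\begin{lemma}\label{three}
{\rm(a)} For small concentric balls with $s<s'$, the triple $(B_{(1-\e)s},B_{(1+\e)s},B_{s'})$ has an exponent which tends to $1$ as $\e\to0$.

{\rm(b)} If $D$ is connected, $E\neq\emptyset$ and $V\Subset D$, then $(E,V,D)$ has a positive exponent. In particular, solutions of $P$, solutions of $L$ and joint solutions have the unique continuation property from open sets.

{\rm(c)} Suppose $\ph(x_0)=0$ and $\ph$ satisfies {\rm(H)} at $x_0$. In any neighbourhood of $x_0$, and for all small $\e>0$, there are open sets $E\subset V\subset D$ with exponent $\theta>\frac12$, such that $\ph\geq-\e$ on $\overline D$ and $\ph>\e$ on $\overline E$. Moreover $V$ contains a curve from $x_0$ to $E$ along which $\ph$ strictly increases.
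\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty(D)$, and suppose $\ph$ satisfies (H) on $\supp\chi$. Suppose $\supp\nabla\chi\subset F_+\cup F_-$, where $F_+\subset E$ and $F_-\subset D$ are compact and $\ph\leq\alpha_\pm$ on $F_\pm$. Suppose also that $\chi=1$ and $\ph\geq\alpha$ on $V\setminus E$, where $\alpha_-<\alpha<\alpha_+$. Applying \eqref{horm} to $\chi v$ and using \eqref{interior} gives
\[
\|v\|_{L^2(V)}\lesssim e^{\tau(\alpha_+-\alpha)}\|v\|_{L^2(E)}+e^{-\tau(\alpha-\alpha_-)}\|v\|_{L^2(D)}
\]
for large $\tau$. Optimizing gives the exponent $(\alpha-\alpha_-)/(\alpha_+-\alpha_-)$.

The function $e^{-\mu\dist(\cdot,o)}$ satisfies (H) on a given small annulus about $o$ when $\mu$ is large. With radial cutoffs this proves (a), and gives a positive exponent for any three small concentric balls. Chains of balls then give (b). For joint solutions, use unique continuation in one variable at a time.

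For (c), take coordinates centred at $x_0$. Choose $c_0,\rho>0$ so small that $\tilde\ph=\ph-c_0|x|^2$ satisfies (H) on $\overline B_\rho$. There is $c_1>0$ such that, with $\eta=c_1\e^2$, we have $c_0|x|^2\geq8\eta$ wherever $|\ph|\geq\e/2$. Put
\begin{gather*}
D=B_\rho\cap\{\ph>-\e\},\qquad E=B_\rho\cap\{\ph>\e+\eta\},\\
Z=B_{\rho/2}\cap\{-\e+\eta<\ph<\e+2\eta\},\qquad V=E\cup(Z\cap\{\tilde\ph>-\eta\}).
\end{gather*}
Choose $\chi\in C_0^\infty(D)$ equal to one on $Z$ and supported in $\{\ph<\e+3\eta\}$. Let $F_+$ be the part of $\supp\chi$ where $\ph\geq\e+2\eta$. Let $F_-$ be the part where $\ph\leq-\e+\eta$ or $|x|\geq\rho/2$. For small $\e$ the argument above applies to $\tilde\ph$, with
\[
\alpha_+=\e-5\eta,\qquad\alpha=-\eta,\qquad\alpha_-=-\e-7\eta .
\]
The exponent is $(\e+6\eta)/(2\e+2\eta)>\frac12$. The gradient curve of $\ph$ from $x_0$ reaches $E$ inside $Z\cap\{\tilde\ph\geq0\}$.
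\end{proof}

The next lemma is the common basis argument for separately harmonic functions; see \cite{Ze} and \cite[Section 3]{O1}.

\begin{lemma}\label{cross}
Suppose $(E_j,V_j,D_j)$ has exponent $\theta_j$ for the equation in the $j$th variable, with $\theta_1+\theta_2>1$ and $E_2\subset V_2$. Let $K$ be a square integrable joint solution on $(D_1\times E_2)\cup(E_1\times D_2)$. Then there is a joint solution on $V_1\times V_2$ which equals $K$ on $V_1\times E_2$.
\end{lemma}

\begin{proof}
Let $R$ be the restriction map from square integrable solutions on $D_1$ to $L^2(E_1)$. For $i\geq0$, let $\Pi_i$ and $\Pi_i'$ be the spectral projections of $R^*R$ and $RR^*$ for the interval $(e^{-2i-2},e^{-2i}]$. Then $R\Pi_i=\Pi_i'R$, and $R$ maps the range of $\Pi_i$ onto that of $\Pi_i'$, with $\|Rv\|\simeq e^{-i}\|v\|$. Letting these operators act in $x$, define
\[
K_i=R^{-1}\Pi_i'\big(K|_{E_1\times D_2}\big).
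\]
This is a joint solution on $D_1\times D_2$, and it equals $\Pi_iK$ on $D_1\times E_2$. Therefore $\|K_i\|_{E_1\times D_2}\lesssim1$ and $\|K_i\|_{E_1\times E_2}\lesssim e^{-i}$. Using the second exponent and then the first,
\[
\|K_i\|_{E_1\times V_2}\lesssim e^{-i\theta_2},\qquad
\|K_i\|_{V_1\times V_2}\lesssim e^{i(1-\theta_1)}\|K_i\|_{E_1\times V_2}\lesssim e^{i(1-\theta_1-\theta_2)} .
\]
So $\sum K_i$ converges on $V_1\times V_2$. Elements of $\ker R$ vanish on $V_1$, so the sum equals $K$ on $V_1\times E_2$.
\end{proof}

\begin{lemma}\label{green}
Suppose $L:\mathcal H\to\mathcal H^*$ has an inverse $G$, with $\Omt$ and $\mathcal H$ as in Section 2. Off the diagonal the kernel of $G$ is a joint solution, for $L$ in $x$ and $L^t$ in $y$. On compact subsets of $\Omt\times\Omt$ we have $|G(x,y)|\lesssim\dist(x,y)^{\frac32-n}$. For every $x\in\Omt$ and every ball $U_0\subset\Omt$,
\[
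\{Gf(x):f\in C_0^\infty(U_0)\}=\C^r.
\]
\end{lemma}

\begin{proof}
Between two balls with disjoint closures in $\Omt$, $G$ is Hilbert--Schmidt by \eqref{interior}. Its range consists of solutions of $L$, and the range of its transpose consists of solutions of $L^t$. So the kernel is a joint solution.

Let $p=4n/(2n-3)$. Then $H^1\subset L^p$, so $G:L^{p'}\to L^p$ is bounded. If $\dist(x,y)=\delta$ is small, \eqref{interior} gives $|Gf(x)|\lesssim\delta^{-n/p}\|f\|_{p'}$ for $f$ supported in $B(y,\delta/4)$. Duality and \eqref{interior} in $y$ give $|G(x,y)|\lesssim\delta^{-2n/p}=\delta^{\frac32-n}$.

Finally, suppose $\xi\cdot Gf(x)=0$ for all $f\in C_0^\infty(U_0)$. Then $\xi^tG(x,\cdot)$ vanishes on $U_0\setminus\{x\}$, and hence on $\Omt\setminus\{x\}$. Apply this to $L(\chi h)$, where $h$ is a frame near $x$ and $\chi$ is a cutoff equal to one near $x$. We get $\xi^th(x)=0$, so $\xi=0$.
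\end{proof}

\section{Proof of Theorem \ref{Carl}}

\subsection{The geometry}
Let $g_0$ be nearly Euclidean, and let $g=e^{2\psi}g_0$, where $\psi=\Psi(|x|^2)$, $\Psi'\geq1$ and $\Psi''\geq0$. For a two-plane $\Pi$, with derivatives taken in $g_0$,
\begin{equation}\label{curv}
\sec_g\Pi=e^{-2\psi}\big(\sec_{g_0}\Pi-\mathrm{tr}_\Pi\nabla^2\psi-|\nabla^{\Pi^\perp}\psi|^2\big)\leq-\Psi'e^{-2\psi}.
\end{equation}
Thus $g$ is complete and negatively curved. Its distance $\dd$ is smooth off the diagonal. The rays from the origin are geodesics, and the balls $\{|x|\leq\rho\}$ are metric balls.

Given $x\neq y$, let $\gamma$ be the unit speed geodesic from $x$ to $y$. We identify the tangent spaces along $\gamma$ by parallel transport, and write $\perp$ for components normal to $\gamma$. If the curvature along $\gamma$ is at most $-\mu$, and $0<\mu\dd^2\leq1$, then
\begin{equation}\label{hess}
\nabla^2\dd\big((v,w),(v,w)\big)\gtrsim\dd^{-1}|v^\perp-w^\perp|^2+\mu\dd\,\big(|v^\perp|^2+|w^\perp|^2\big).
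\end{equation}
Indeed, by the second variation formula the left side is at least $\int_0^\dd(|J'|^2+\mu|J|^2)$, where $J$ is the Jacobi field with end values $v^\perp,w^\perp$. Now use $|v^\perp-w^\perp|^2\leq\dd\int|J'|^2$ and $\max|J|^2\leq2\dd^{-1}\int|J|^2+2\dd\int|J'|^2$.

For the rest of this section $\psi=\lambda(|x|^2-\sigma)$, $\lambda$ is large, and $\kappa$ means $\kappa(x)$. Constants depend only on $g_0$. Suppose $|x|\leq2$ and $|x-y|\leq2\lambda^{-3}$. On a Euclidean ball of radius $C\lambda^{-3}$ about $x$, the conformal factor changes by a factor $1+O(\lambda^{-2})$. So $\gamma$ stays in such a ball, and
\begin{equation}\label{comp}
\kappa(y)\simeq\kappa,\qquad\kappa\dd\simeq|x-y|\lesssim\lambda^{-3}.
\end{equation}
Along $\gamma$ the curvature of $g$ satisfies
\[
\sec\leq-\tfrac12\lambda\kappa^2,\qquad|\mathrm{Rm}|\lesssim\lambda^2\kappa^2,\qquad|\nabla\mathrm{Rm}|\lesssim\lambda^3\kappa^3 .
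\]
In the rest of the section, derivatives and volumes are those of $g$ unless marked with a $0$. The Jacobi equation gives
\[
\dd\,\nabla_y^2\dd=g^\perp+O(\lambda^{-4}),
\]
and the volume density in polar coordinates about $x$ is comparable to $\dd^{n-1}$. It also gives
\[
\Delta_y\dd=\frac{n-1}{\dd}-\int_0^\dd\frac{t^2}{\dd^2}\,\mathrm{Ric}(\dot\gamma,\dot\gamma)\,dt+O(\lambda^4\kappa^4\dd^3),
\]
and the same formula for $\Delta_x\dd$ with $\gamma$ reversed. The Ricci term varies by $O(\lambda^3\kappa^3\dd)$ along $\gamma$. So, with $\Box=\Delta_x-\Delta_y$,
\begin{equation}\label{boxd}
|\Box\dd|\lesssim\lambda^3\kappa^3\dd^2\lesssim\kappa^2\dd .
\end{equation}

Regard $\Theta$ as a function of $t=\dd>1$. Then
\[
t\Theta'=\Big(k+\frac4\ell\Big)\Theta,\qquad t^2\Theta''=\Big(k(k-1)+\frac{8(k-1)}{\ell}+\frac{12}{\ell^2}\Big)\Theta .
\]
Since $k>1$, this gives
\begin{equation}\label{theta}
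\Theta'\simeq\Theta/\ell,\qquad\Theta''\simeq\Theta/\ell^2,\qquad t\Theta'\geq k\Theta .
\end{equation}

\subsection{The energy estimate}
It suffices to treat smooth real $w$. Put
\[
\phi=\kappa^{-\frac{n-2}2},\qquad F=\frac{w}{\phi(x)\phi(y)},\qquad HF=\nabla_xF+\nabla_yF,\qquad\omega=\frac{\kappa^2\dd\,\Theta}{\ell}.
\]
Integrals are over $\{\dd>1\}$. We use the following identity, which holds for a metric of any signature with Laplacian $\Box'$:
\begin{equation}\label{ident}
\begin{split}
-\int\Box'F\,\langle\grad\Xi,\grad F\rangle=\int\Big(&\nabla^2\Xi(\grad F,\grad F)\\
&-\tfrac12\Box'\Xi\,\langle\grad F,\grad F\rangle\Big).
\end{split}
\end{equation}
Our functions $\Xi$ are $C^2$ and vanish for $\dd\leq1$, so there are no boundary terms.

\medskip
\noindent\textbf{Claim 1.}
\[
\int\frac{\Theta}{\ell\dd}|HF|^2+\lambda\int\omega|\nabla_y^\perp F|^2\lesssim\int\Theta|\Box F|^2+\int\omega|\nabla F|^2 .
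\]

Apply \eqref{ident} to the metric $g\oplus(-g)$ and $\Xi=\Theta(\dd)$. This metric has the same connection as $g\oplus g$, and $\grad F=(\nabla_xF,-\nabla_yF)$. The vector $\grad\dd$ is null, and $\langle\grad\dd,\grad F\rangle=-\dot\gamma\cdot HF$. Hence
\begin{align*}
\int\Theta'\,\Box F\,(\dot\gamma\cdot HF)={}&\int\Theta''(\dot\gamma\cdot HF)^2+\int\Theta'\,\nabla^2\dd(\grad F,\grad F)\\
&-\frac12\int\Theta'\,\Box\dd\,\big(|\nabla_xF|^2-|\nabla_yF|^2\big).
\end{align*}
By \eqref{theta}, the left side is at most half of the first term on the right, plus $C\int\Theta|\Box F|^2$. That first term controls the component of $HF$ along $\gamma$, since $\Theta''\gtrsim\Theta/(\ell\dd)$. By \eqref{hess} with $\mu=\lambda\kappa^2/2$, the second term controls $(HF)^\perp$ and $\nabla_y^\perp F$ with the stated weights. The last term is $O(\int\omega|\nabla F|^2)$ by \eqref{boxd}. This proves Claim 1.

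\medskip
\noindent\textbf{Claim 2.}
\[
\int\omega\big(|\nabla_yF|^2+\ell^{-2}|F|^2\big)\lesssim\int\omega|\nabla_y^\perp F|^2+\lambda^{-6}\int\Theta|\Delta_yF|^2 .
\]

Fix $x$ and use polar coordinates in $y$, with $t=\dd$. Apply \eqref{ident} to the metric $g$, with $\Xi'(t)=t\Theta$. The integrand on the right is
\[
\tfrac12\big(t\Theta'-(n-2)\Theta\big)|\partial_tF|^2-\tfrac12\big(t\Theta'+(n-2)\Theta\big)|\nabla^\perp_yF|^2+O(\lambda^{-4})\Theta|\nabla_yF|^2 .
\]
Both coefficients are comparable to $t\Theta/\ell$, because $k>n-2$. The integrand on the left is at most
\[
\e\,\frac{t\Theta}{\ell}|\partial_tF|^2+C_\e\,t\ell\,\Theta|\Delta_yF|^2 .
\]
Take $\e$ small, multiply by $\kappa^2$, and integrate in $x$. Since $\kappa^2t\ell\lesssim\lambda^{-6}$, this bounds the gradient term.

Next, $\Lambda(t)=t^n\Theta/\ell^2=t^{n+k-4}(t-1)^2$ vanishes at $t=1$ and has $\Lambda'\simeq\Lambda/\ell$. Integration by parts gives
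\[
\int_1^\infty\Lambda'|F|^2\,dt\leq4\int_1^\infty\frac{\Lambda^2}{\Lambda'}|\partial_tF|^2\,dt .
\]
Integrating over directions and over $x$ gives $\int\omega\ell^{-2}|F|^2\lesssim\int\omega|\partial_tF|^2$. This proves Claim 2.

\medskip
Now set
\[
\mathcal E=\int\frac{\Theta}{\ell\dd}|HF|^2+\lambda\int\omega\big(|\nabla F|^2+\ell^{-2}|F|^2\big).
\]
We have $|\nabla_xF|\leq|HF|+|\nabla_yF|$, and $\lambda\omega\leq\Theta/(\ell\dd)$ by \eqref{comp}. So the two claims give
\[
\mathcal E\lesssim\int\Theta\big(|\Delta_xF|^2+|\Delta_yF|^2\big)+\lambda^{-1}\mathcal E .
\]
The conformal transformation law for the Laplacian is
\[
\Delta(u/\phi)=\kappa^2\phi^{-1}\Delta_0u-Q\,u/\phi,\qquad Q=\kappa^2\phi^{-1}\Delta_0\phi=O(\lambda^2\kappa^2).
\]
By \eqref{comp}, $\Theta Q^2\lesssim\lambda^{-2}\omega\ell^{-2}$, so the terms containing $Q$ can be absorbed. Also
\begin{equation}\label{meas}
\phi(x)^{-2}\phi(y)^{-2}\,dV\,dV\simeq\kappa^{-4}\,dV_0\,dV_0 .
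\end{equation}
Therefore
\begin{equation}\label{energy}
\mathcal E\lesssim\iint\Theta\big(|\Delta_{0,x}w|^2+|\Delta_{0,y}w|^2\big)\,dV_0\,dV_0 .
\end{equation}

\subsection{The unbounded factor}
It remains to insert $\beta$, using the term $HF$.

\medskip
\noindent\textbf{Claim 3.}
\[
\lambda^{\frac12}\int\Theta\,\ell^{-2}\kappa^2\beta(x)^2|F|^2\lesssim\|\beta\|_{2n}^2\,\mathcal E .
\]

For $t>1$ define $f_t\geq0$ by
\[
f_t(x)^2=\int_{S_x}|F(x,\exp_xt\xi)|^2\,d\xi ,
\]
where $S_x$ is the unit sphere of $g$ at $x$. Move $x$ with unit velocity $v$ and transport $\xi$ in parallel, which preserves $d\xi$. Then $\exp_xt\xi$ moves with velocity $J(t)=v+O(\lambda^2\kappa^2t^2)$, where $J$ is the Jacobi field with $J(0)=v$ and $J'(0)=0$. By Cauchy--Schwarz,
\[
|\nabla f_t|^2\lesssim\int_{S_x}\big(|HF|^2+\lambda^4\kappa^4t^4|\nabla_yF|^2\big)\,d\xi .
\]
Since $\lambda^4\kappa^4t^4\,\Theta/(\ell t)\lesssim\lambda^{-2}\omega$, it follows that
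\begin{equation}\label{slices}
\begin{split}
\mathcal E&\gtrsim\int_1^\infty t^{n-1}\frac{\Theta}{\ell^2}\Big(\frac\ell t\|\nabla f_t\|^2+\lambda\frac t\ell\|\kappa f_t\|^2\Big)dt\\
&\geq2\lambda^{\frac12}\int_1^\infty t^{n-1}\frac{\Theta}{\ell^2}\|\nabla f_t\|\,\|\kappa f_t\|\,dt,
\end{split}
\end{equation}
with norms in $L^2(dV)$. Now $\kappa^2\,dV=\phi^2\,dV_0$. Also $\Delta_0\phi\geq0$, because $\psi$ is convex. Hence
\[
\|\nabla f_t\|^2=\int\phi^2|\nabla f_t|_0^2\,dV_0=\int\big(|\nabla(\phi f_t)|_0^2+\phi\,\Delta_0\phi\,f_t^2\big)dV_0\geq\int|\nabla(\phi f_t)|_0^2\,dV_0 .
\]
So \eqref{GN}, applied to $\phi f_t$, gives $\|\beta\kappa f_t\|^2\lesssim\|\beta\|_{2n}^2\|\kappa f_t\|\,\|\nabla f_t\|$. With \eqref{slices} this proves Claim 3.

\medskip
Claim 3, \eqref{meas} and \eqref{energy} give the part of Theorem \ref{Carl} containing $\beta(x)$. The other part follows by exchanging $x$ and $y$. \qed

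\section{Continuing the Kernel}

We now begin the proof of Proposition \ref{Kernel}. Choose $o\in U$ very close to $p$, and put $s=\dist(o,\partial U)$ and $B=B(o,s)$. We may assume that $B(o,6s)$ lies in the given neighbourhood of $p$, does not contain $U$, and carries normal coordinates $z$ and frames for $L_1$ and $L_2^t$. Using the frames, we take $K$ to be a joint solution of two drift equations.

\subsection{A first cross}
The connected set $U$ meets the shell $D_1=\{2s<|z|<5s\}$. Choose a ball $E_1\Subset U\cap D_1$, and let $V_1=\{3s<|z|<4s\}$. By Lemma \ref{three}(b) this triple has some exponent $\theta_1>0$. By Lemma \ref{three}(a), for small $\e$ the balls
\[
E_2=B(o,(1-\e)s),\qquad V_2=B(o,(1+\e)s),\qquad D_2=B(o,\tfrac32s)
\]
have an exponent $\theta_2>1-\theta_1$. Lemma \ref{cross} gives a joint solution on $V_1\times V_2$. It equals $K$ on $V_1\times B$, by unique continuation in $y$. In the same way, after decreasing $\e$, we extend $K$ to $V_2\times V_1$. Put $c=1/(1+\e)\in(\frac23,1)$.

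Now invert, by using $x=sz/|z|^2$ as coordinates. Then $B\setminus\{o\}$ becomes $\{|x|>1\}$. On $|x|\geq\frac15$ the metric of $M$ is $s^2|x|^{-4}(I+e(x))$, where $\partial^\alpha e=O(s^2|x|^{-2-|\alpha|})$, and $e(x)x=0$ by the Gauss lemma. Cut $e$ off between $|x|=\frac15$ and $|x|=\frac14$. If $s$ was chosen small enough, we obtain a nearly Euclidean metric $g_0$. It is conformal to the metric of $M$ on $\mathcal A=\{|x|>\frac14\}$.

So $K$ is a joint solution of two drift equations for $g_0$, on the set $W$ of pairs $x\neq y$ in $\mathcal A$ for which
\[
\max(|x|,|y|)>1,\qquad\mbox{or}\qquad\min(|x|,|y|)<\tfrac13\ \mbox{ and }\ \max(|x|,|y|)>c .
\]

\subsection{Reaching the diagonal}

\begin{lemma}\label{extend}
There is a joint solution on $\{|x|,|y|>c,\ x\neq y\}$ which agrees with $K$ where both are defined.
\end{lemma}

\begin{proof}
An \emph{outward path} from $(x,y)$ is the path $(\tau x,y)$, $\tau\geq1$, if $|x|\geq|y|$, or the path $(x,\tau y)$, $\tau\geq1$, if $|y|\geq|x|$. Call an open set of distinct pairs in $\mathcal A$ \emph{saturated} if it contains the outward paths from its points. The set $W$ is saturated. A \emph{continuation} is a joint solution on a saturated set which equals $K$ where $\max(|x|,|y|)>2$. By unique continuation along outward paths, any two continuations agree on their common domain. So there is a largest one. We denote it by $K$ again, and its domain by $O\supset W$.

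Suppose $\zeta$ is a pair of distinct points in $\{|x|>c\}$ with $\zeta\notin O$. Take a smooth convex function $\Psi_1$ which vanishes for $t\leq c^2$ and is positive for $t>c^2$. Consider the metric $g$ of \eqref{curv} with $\Psi(t)=t+\mu\Psi_1(t)$. As $\mu\to\infty$, the diameter of $\{|x|\leq c\}$ stays bounded, while $\dd(\zeta)\to\infty$. Fix $\mu$ so that $\dd(\zeta)$ exceeds this diameter.

By the definition of $W$, the pairs in $\mathcal A^2\setminus O$ with $\dd\geq\dd(\zeta)$ form a compact subset of $\{\frac13\leq|x|,|y|\leq1\}$. Let $\zeta_0=(x_0,y_0)$ maximize $\dd$ on this subset, and put $t=\dd(\zeta_0)$. Then $O$ contains $O_t=\mathcal A^2\cap\{\dd>t\}$. Since the distance from the origin is convex along geodesics, the first variation formula shows that $\dd$ increases strictly along outward paths. In particular $O_t$ is saturated.

Use normal coordinates $v$ at $x_0$ and $w$ at $y_0$ for the metric $g$. Let $e_1=\nabla_x\dd$ and $e_2=\nabla_y\dd$ at $\zeta_0$. By \eqref{curv} and \eqref{hess}, the Hessian of $\dd$ there is at least $8\e_0(|v^\perp|^2+|w^\perp|^2)$ for some $\e_0>0$. Put
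\begin{align*}
\ph_1&=e_1\cdot v+3\e_0|v^\perp|^2-\e_0(e_1\cdot v)^2,\\
\ph_2&=e_2\cdot w+3\e_0|w^\perp|^2-\e_0(e_2\cdot w)^2 .
\end{align*}
These satisfy (H) for $g$ at $x_0$ and $y_0$. By Taylor's formula, $\dd\geq t+\ph_1(x)+\ph_2(y)$ near $\zeta_0$.

Our equations are also drift equations for $g$. So Lemma \ref{three}(c), with the same $\e$ in both variables, gives triples $(E_j,V_j,D_j)$ with exponents greater than $\frac12$. The closure of the corresponding cross lies in $\{\ph_1+\ph_2>0\}$, and hence in $O_t$. Lemma \ref{cross} gives a joint solution $\tilde K$ on $V_1\times V_2$, equal to $K$ on $V_1\times E_2$.

Keep $x=x_0$ and let $y$ follow the curve of Lemma \ref{three}(c). Apart from its initial point $\zeta_0$, this path lies in $O_t$, so $\tilde K=K$ near it. Choose a ball $B_0\subset V_1\times V_2$ about $\zeta_0$ so small that $B_0\cap O_t$ is connected. Then $\tilde K=K$ on $B_0\cap O_t$, and we have a joint solution on $O_t\cup B_0$.

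Outward paths from points close enough to $\zeta_0$ enter $O_t$ before they leave $B_0$. Together with $O_t$, they form a saturated subset of $O_t\cup B_0$ containing $\zeta_0$. Thus $\zeta_0\in O$, a contradiction.
\end{proof}

\section{The Kernel near the Diagonal}

It remains to prove \eqref{small}. We keep the coordinates of Section 5, and let $b_1,b_2$ be the drift coefficients for $g_0$, set equal to zero outside $\{c\leq|x|\leq2\}$. All derivatives and volumes are now those of $g_0$. Fix numbers with
\begin{equation}\label{eta}
c^2<\sigma_0<\sigma_*<1,\qquad0<\eta<\tfrac14,\qquad8k\eta<1-\eta-\sigma_*,
\end{equation}
and $0<\rho_0<\sqrt{\sigma_0}-c$. By hypothesis, and by continuity away from the diagonal,
\begin{equation}\label{known}
|K|\lesssim|x-y|^{\frac32-n}\qquad\mbox{if }1+\tfrac\eta2\leq|x|^2\leq2,\quad|x-y|\leq\rho_0 .
\end{equation}
For $\sigma_0\leq\sigma\leq\sigma_*$ and large $\lambda$ define the finite quantity
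\[
S(\sigma,\lambda)=1+\sup\big\{|K(x,y)|:\ \sigma\leq|x|^2\leq2,\ \tfrac14\lambda^{-3}\leq|x-y|\leq\rho_0\big\}.
\]
Constants below are independent of $\sigma$ and $\lambda$.

\begin{lemma}\label{step}
There is $C_0$ such that, for large $\lambda$, the set
\[
Z=\big\{|x|^2\leq1+\eta,\ \ C_0\kappa(x)\leq|x-y|\leq\tfrac12\lambda^{-3}\big\}
\]
satisfies
\[
\iint_Z\kappa(x)^{-k}|x-y|^{k-2}|K|^2\lesssim\lambda^6e^{k\lambda(1+3\eta-\sigma)}S(\sigma,\lambda)^2 .
\]
\end{lemma}

\begin{proof}
Let $\chi=\chi_1(x)\chi_2(\lambda^3|x-y|)$. Here $\chi_1=1$ for $|x|^2\leq1+\eta$ and $\chi_1=0$ for $|x|^2\geq1+2\eta$, while $\chi_2=1$ on $[0,\frac12]$ and $\supp\chi_2\subset[0,1)$.

If $|x|\leq2$, $|x-y|\leq2\lambda^{-3}$ and $\dd\geq\frac12$, then \eqref{comp} gives $\kappa(x)<1$. This means $|x|^2>\sigma$, so $K$ is defined there. We can therefore apply Theorem \ref{Carl} to the components of $w=\chi K$, cut off inside $\{\dd<1\}$. We take
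\[
\beta^2=1+\mathcal M\big(|b_1|^2+|b_2|^2\big)\mbox{ on }\{|x|<2\},\qquad\beta=0\mbox{ elsewhere},
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Then $\beta\in L^{2n}$.

Let
\[
R=\{\dd>1,\ |x|^2\leq1+3\eta,\ |x-y|\leq2\lambda^{-3}\},
\]
and let $R'$ be the part of $R$ where $|x|^2\geq1+\frac\eta2$ or $|x-y|\geq\frac14\lambda^{-3}$. Thus $\chi=1$ on $R\setminus R'$.

To a point $\zeta\in\supp\chi\cap\{\dd>1\}$ attach the Euclidean ball $B_\zeta\subset\R^{2n}$ of radius $\delta=c_0\kappa\ell$, where $c_0$ is small and fixed. Since $|\nabla\dd|\lesssim\kappa^{-1}$, the functions $\kappa,\ell,\Theta,\delta$ are comparable on $B_\zeta$ to their values at $\zeta$. Also $B_\zeta\subset R$, and $B_\zeta\subset R'$ if $\zeta\in\supp\nabla\chi$. We have $|\nabla\chi|\lesssim\lambda^3$ and $|\nabla^2\chi|\lesssim\lambda^3\delta^{-1}$. So the two equations and \eqref{interior} give, at $\zeta$,
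\[
|\Delta_xw|^2+|\Delta_yw|^2\lesssim\big(|b_1(x)|^2+|b_2(y)|^2+\lambda^6\mathbf 1_{\supp\nabla\chi}\big)\,\delta^{-2-2n}\int_{B_\zeta}|K|^2 .
\]
Multiply by $\Theta$, integrate, and exchange the order of integration. The resulting averages of $|b_j|^2$ are bounded by $C\beta^2$. Writing $\varpi=\Theta(\kappa\ell)^{-2}(\beta(x)^2+\beta(y)^2)$, we obtain
\[
\lambda^{\frac12}\iint_{\dd>1}\varpi|w|^2\lesssim\iint_{\dd>1}\varpi|w|^2+\lambda^6\iint_{R'}\varpi|K|^2 .
\]
The first term on the right is finite, and is absorbed for large $\lambda$.

Now $\Theta(\kappa\ell)^{-2}\lesssim\kappa^{-k}|x-y|^{k-2}$, and the two sides are comparable when $\dd\geq2$. For large $C_0$ we have $\dd\geq2$ and $w=K$ on $Z$. On $R'$ we have $\kappa^{-k}\leq e^{k\lambda(1+3\eta-\sigma)}$, and $|K|\lesssim S(\sigma,\lambda)|x-y|^{\frac32-n}$ by \eqref{known} and the definition of $S$. Finally,
\[
|x-y|^{k-2}|x-y|^{3-2n}=|x-y|^{\frac12-n}
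\]
is locally integrable in each variable, and $\beta^2\in L^1$. This gives the lemma.
\end{proof}

The right side of Lemma \ref{step} contains $S(\sigma,\lambda)$, about which we know nothing so far. We first use the lemma to bound this quantity. Take $\lambda_0$ large and put
\[
\lambda_{j+1}=\lambda_j^2,\qquad\sigma_{j+1}=\sigma_j+2\lambda_j^{-1/2},\qquad S_j=S(\sigma_j,\lambda_j).
\]
For large $\lambda_0$, all the $\sigma_j$ are less than $\sigma_*$.

\begin{lemma}\label{growth}
We have $S_j\leq S_0\,e^{C\sqrt{\lambda_j}}$.
\end{lemma}

\begin{proof}
Let $(x,y)$ be a point in the supremum defining $S_{j+1}$. If $|x-y|\geq\frac14\lambda_j^{-3}$, then $|K(x,y)|\leq S_j$. If $|x|^2\geq1+\frac\eta2$, then \eqref{known} bounds $|K(x,y)|$ by a power of $\lambda_j$.

In the remaining case, consider the ball of radius $\lambda_j^{-7}$ about $(x,y)$, and use the parameters $(\sigma_j,\lambda_j)$. On this ball $\kappa\leq e^{-\sqrt{\lambda_j}}$, while the distance between the two points is at least $\frac18\lambda_j^{-6}$. So the ball lies in $Z$. The weight in Lemma \ref{step} is bounded below on $Z$, so that lemma and \eqref{interior} give $|K(x,y)|\leq e^{C\lambda_j}S_j$.

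Thus $S_{j+1}\leq e^{C\lambda_j}S_j$. The result follows, since $\lambda_0+\dots+\lambda_{j-1}\leq2\lambda_{j-1}=2\sqrt{\lambda_j}$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{Kernel}]
Let $V=\{1-\eta<|x|^2<1+\eta\}$. This is a connected neighbourhood of $\partial B$, and Lemma \ref{extend} provides the required extension of $K$. Put
\[
\tau_j=C_0e^{-\lambda_j(1-\eta-\sigma_j)} .
\]
Fix any $C_1>1$, and use the parameters $(\sigma_j,\lambda_j)$. For large $j$, the pairs with $x\in V$ and $\tau_j\leq|x-y|\leq C_1\tau_j$ lie in $Z$. On these pairs $\kappa^{-k}\geq e^{k\lambda_j(1-\eta-\sigma_j)}$. Since $n-k=\frac12$, Lemmas \ref{step} and \ref{growth} give
\[
\tau_j^{n-2}\iint_{x\in V,\ \tau_j\leq|x-y|\leq C_1\tau_j}|K|^2\lesssim\tau_j^{\frac12}\,\lambda_j^6\,e^{4k\eta\lambda_j+C\sqrt{\lambda_j}} .
\]
The right side tends to zero by \eqref{eta}. On $\overline V$ the distance and volume of $M$ are comparable to the Euclidean ones, and the frames and their inverses are bounded. So for a suitable $C_1$, \eqref{small} holds with $t_j$ a fixed multiple of $\tau_j$.
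\end{proof}

\end{document}
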